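# Discrete honeycombs, continued fractions and the number of edge states

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cut the tight binding model of graphene along a straight line. We prove that the number of low energy states bound to the cut is governed by the continued fraction of its slope, through two-sided bounds valid in every direction. Away from band crossings, a typical rational edge of period $N$ carries $N^{1-(\kappa+o(1))/\log\log N}$ edge states of nonzero energy per quasimomentum, with an explicit constant $\kappa=2.036\ldots$. A typical irrational edge carries $E^{(\kappa+o(1))/\log\log(1/E)}$ states per unit length with energy in $[-E,E]$. As a consequence, waves leave a typical irrational edge more slowly than any power of time, although the spectrum is absolutely continuous.

## 1. Introduction

Let $\mathbb H\subset\mathbb R^2$ be the honeycomb structure, the union of two triangular lattices of $A$-sites and $B$-sites. The tight binding Hamiltonian of graphene, $H_{\rm bulk}$, is the nearest neighbor adjacency operator on $l^2(\mathbb H)$. Fix a line $\mathbf l$, the *edge*. Let $\mathbb H_\sharp$ be the set of sites in a closed half-plane bounded by $\mathbf l$, and let $H_\sharp$ be the compression of $H_{\rm bulk}$ to $l^2(\mathbb H_\sharp)$.

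If $\mathbf l$ is parallel to a lattice vector, the edge is *rational*, and $H_\sharp$ decomposes into operators $H_\sharp(k)$ indexed by the parallel quasimomentum. The essential spectrum of $H_\sharp(k)$ has a gap $(-\delta(k),\delta(k))$. It closes at one or two values of $k$, the *band crossings*. Eigenvectors with energy in the gap are *edge states*.

Fefferman, Fliss and Weinstein [FFW] classified the edge states of zero energy; there is at most one for each $k$. They also found numerically curves of edge states of nonzero energy, which they called dispersive. The number of curves grew along some sequences of edges but not visibly along others. They asked whether all curves end at band crossings, what explains the number of curves, and how a state placed near an irrational edge evolves over long times (problems (c), (d), (e) of [FFW, §1.2]).

*We show that the last two questions are controlled by one arithmetic quantity, and we answer the first in the negative.*

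The vectors $\mathbf e^1,\mathbf e^2,\mathbf e^3$ joining an $A$-site to its neighbors have components $d_1\le d_2\le d_3$ along the inward normal to $\mathbf l$, after relabeling. We define the *slope* of the edge, and the *depth* of a site $\omega$, by
$$\alpha=\frac{d_2-d_1}{d_3-d_1},\qquad x(\omega)=\frac{\text{signed distance from }\omega\text{ to }\mathbf l}{d_3-d_1}.$$
The values $\alpha=0,1$ give the classical zigzag edges, which we exclude. The edge labeled in [FFW] by coprime $a_{11},a_{12}>0$ has $\alpha=p/N$, where $N=a_{11}+a_{12}$ and $p\in\{a_{11},a_{12}\}$. It is of *zigzag type* if $p+N\not\equiv0 \pmod 3$, and of *armchair type* otherwise.

Let $p_i/q_i$ be the convergents of $\alpha=[0;a_1,a_2,\dots]$, starting from $p_0/q_0=0/1$. For rational $\alpha$ we take the last partial quotient to be at least $2$. Our arithmetic quantity is the sum of the partial quotients that follow convergents of zigzag type:
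$$Z_n=\sum_{\substack{0\le i<n\\ p_i+q_i\not\equiv0\ (\mathrm{mod}\ 3)}}a_{i+1}.$$
With $\mathrm{Cl}_2(\vartheta)=-\int_0^\vartheta\log|2\sin(s/2)|\,ds$ the Clausen function, put
$$\gamma=\frac5{3\pi}\,\mathrm{Cl}_2\Big(\frac\pi3\Big)=0.5384\ldots,\qquad \kappa=\frac{\pi^2}{9\gamma}=2.036\ldots.$$

### 1.1. Summary of results

Our main results, Theorems 1.1–1.3, say that *there is one state per length $q_n$ with energy below $e^{-\gamma Z_n}$*, up to a power of $q_n$ in the energy. All constants $C,c$ are absolute. In particular, they do not depend on the direction or the position of $\mathbf l$.

**1.** *Rational edges (Section 3).* Let $\mathfrak n(k)$ be the number of eigenvalues of $H_\sharp(k)$ in $(0,\delta(k))$, counted with multiplicity. We recall in Section 2 that $\delta(k)$ is comparable to $1/N$ times the distance from $k$ to the band crossings.

**Theorem 1.1.** *Let $\alpha=p/N$ in lowest terms, let $\delta=\delta(k)>0$, and let $q_n\ge2$.*

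(a) *If $q_n^{-C}e^{\gamma Z_n}\ge1/\delta$, then $\mathfrak n(k)\ge N/q_n$.*

(b) *If $q_n^{C}e^{\gamma Z_n}\le N/\log N$, then $\mathfrak n(k)\le CN/q_n$.*

(c) *If $q_n=N$ and $\mathfrak n(k)\ge1$, the smallest positive eigenvalue is $\exp\big(-\gamma Z_n+O(\log(N/\delta))\big)$.*

**2.** *Irrational edges (Section 4).* The spectral measure of $H_\sharp$ at a site depends only on $\alpha$, the sublattice and the depth $x$. Call it $\mu_x^A$ or $\mu_x^B$, and set
$$\nu_R=\int_0^R(\mu^A_x+\mu^B_x)\,dx,\qquad \mathcal N(E)=\nu_{1/E}([-E,E]).$$
For irrational $\alpha$ the depths equidistribute. So, for every position of $\mathbf l$, $\nu_R$ is the density of states per unit length in the strip of depth $R$. Thus $\mathcal N(E)$ counts the states with energy in $[-E,E]$ that lie within one wavelength of the edge. The bulk density of states would give $\mathcal N(E)\asymp E$.

**Theorem 1.2.** *Let $\alpha$ be irrational, $q_n\ge2$ and $0<E\le1/q_n$.*

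(a) *If $E\ge q_n^Ce^{-\gamma Z_n}$, then $\mathcal N(E)\ge1/q_n$ and $\nu_1([-E,E])\ge c/q_n^3$.*

(b) *If $E\le q_n^{-C}e^{-\gamma Z_n}$, then $\mathcal N(E)\le C/q_n$.*

**3.** *Typical edges (Section 6).* The probability of return to the initial site, averaged over time and over the sites of depth less than $1$, is
$$\mathcal R(\tau)=\frac1\tau\int_0^\tau\int_0^1\sum_{\bullet=A,B}\Big|\int e^{-it\lambda}\,d\mu_x^\bullet(\lambda)\Big|^2dx\,dt .$$

**Theorem 1.3.** (a) *Fix $\epsilon>0$. For a proportion tending to $1$ of the reduced fractions $p/N$ with denominator $N\to\infty$,*
$$N^{1-(\kappa+\epsilon)/\log\log N}\le\mathfrak n(k)\le N^{1-(\kappa-\epsilon)/\log\log N}$$
*for all $k$ at distance at least $1/\log N$ from the band crossings.*

(b) *As $E\to0$,*
$$\frac{\log\log(1/E)}{\log(1/E)}\,\log\frac1{\mathcal N(E)}\longrightarrow\kappa$$
*in Lebesgue measure with respect to $\alpha$. For almost every $\alpha$ the upper limit equals $\kappa$.*

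(c) *For almost every $\alpha$, $\mathcal R(\tau)\ge\tau^{-13/\log\log\tau}$ for all large $\tau$.*

**4.** *Radiation (Section 7).* The slow decay in (c) is not caused by bound states. Let $\chi_R$ be the projection onto the sites of depth less than $R$.

**Theorem 1.4.** *Let $\alpha$ be irrational. On the orthogonal complement of its kernel, $H_\sharp$ is purely absolutely continuous, and $\chi_Re^{-itH_\sharp}\to0$ strongly as $|t|\to\infty$, for every $R$. The kernel is trivial for almost every position of $\mathbf l$. In particular, $\mathcal R(\tau)\to0$.*

**5.** *The numerical observations of [FFW] (Section 3).*

**Theorem 1.5.** (a) *For a rational edge of zigzag type, $\mathfrak n(k)=0$ in a punctured neighborhood of each band crossing.*

(b) *For the edges $(a_{11},a_{12})=(N-1,1)$ we have $(\frac29-o(1))N\le\mathfrak n(k)\le N$, for $k$ at distance at least $1/\log N$ from the band crossings.*

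(c) *If all partial quotients of $p/N$ are at most $K$, as for the Fibonacci edges, then $\mathfrak n(k)\le C_KN^{1-c_K}$ with $c_K>0$.*

By (a), no dispersive curve of a zigzag type edge reaches a band crossing, contrary to what the computed pictures suggest. By (c) and Theorem 1.3(a), the Fibonacci edges are atypical.

*Remark 1.6 (Heuristic mechanism).* Suppose that $p_i/q_i$ is of zigzag type and $a_{i+1}$ is large. Then the edge alternates between long stretches of the two possible terminations in the direction $p_i/q_i$. At a given quasimomentum only one termination carries a flat band state, and the two flat bands live on opposite sublattices. Their coupling across the junctions is exponentially small in $a_{i+1}$. The theorems say that these exponents add over all scales.

### 1.2. Relation to previous work and some open questions

Densities of zero energy states for general orientations were computed in the physics literature [AkB, DUM]. It was observed in [WAG] that in finite samples most such states move to small nonzero energies. Rigorous results concern energy exactly zero: the classification in [FFW], and the index theorem of Schulz-Baldes and Stoiber [SS], which gives the signed density of zero modes at any angle. For irrational cuts and line defects in continuum models with a bulk gap, see [Go, AW]. We know of no earlier count of the dispersive states, and no earlier estimate of the density of states near zero for an irrational edge.

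Our proof reduces the problem to the small singular values of a scalar Toeplitz operator, and then to the oscillation of a logarithmic potential. Combining the Adamyan–Arov–Krein theorem [AAK] with potential theory is an idea from rational approximation [Pa]. Splitting the argument of a symbol into a monotone part and a conjugate function is familiar from Beurling–Malliavin theory [MP].

Proposition 5.2 is a relative of the results of Bettin and Drappeau [BD] on Sudler products (see also [AiB]), where $\mathrm{Cl}_2(\pi/3)$ and sums of partial quotients also appear. Sums of partial quotients with congruence conditions occur in discrepancy theory [Bo]. Theorem 1.4 is in the spirit of Rosenblum's theorem on scalar Toeplitz operators [Ro].

Three questions remain open here. We have no upper bound on $\mathcal R(\tau)$ matching Theorem 1.3(c). For bounded partial quotients our error terms are as large as the main terms, so we do not decide whether $\mathfrak n(k)$ is bounded along the Fibonacci edges. Finally, we do not treat the end points of the curves for armchair type edges.

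### 1.3. Structure of the paper

Section 2 reduces a rational edge to a Toeplitz operator. Section 3 states the key estimate, Proposition 3.1, and deduces Theorems 1.1 and 1.5. Section 4 passes to irrational edges. Proposition 3.1 is proved in Section 5. Sections 6 and 7 prove Theorems 1.3 and 1.4. Two computations are deferred to the appendices.

### 1.4. Notation

1. We write $e(t)=e^{2\pi it}$ and $\operatorname{osc}=\sup-\inf$. On $\mathbb R$ we expand functions in the exponentials $e(\xi t)$. The conjugation operator $\mathcal H$ has multiplier $-i\operatorname{sgn}\xi$.

2. On the Hardy space $H^2$ of the disc, $T_a=P_+a$ and $\Gamma_a=(1-P_+)a$ are the Toeplitz and Hankel operators. Thus $\|a\psi\|^2=\|T_a\psi\|^2+\|\Gamma_a\psi\|^2$, and $T_{ab}=T_aT_b$ if $b$ or $\bar a$ is analytic.

3. We put $\varepsilon_i=q_i\alpha-p_i$. Except at the last convergent of a rational number, where $\varepsilon_i=0$,
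$$\frac1{2q_{i+1}}\le|\varepsilon_i|\le\frac1{q_{i+1}},\qquad\frac1{q_i|\varepsilon_i|}=a_{i+1}+O(1).\tag{1.1}$$
Also $q_{i+2}\ge2q_i$ and $Z_n\le q_n$, and any $q_n$ consecutive multiples of $\alpha$ are $1/(2q_n)$-separated modulo $1$.

## 2. Mathematical framework

### 2.1. Coordinates adapted to the edge

Label the $A$-sites by $(l_1,l_2)\in\mathbb Z^2$, using the basis $\mathbf e^2-\mathbf e^1$, $\mathbf e^3-\mathbf e^1$. Give the $B$-site $\omega+\mathbf e^1$ the label of $\omega$. Since $d_1+d_2+d_3=0$, the depths of these two sites are
$$x_0+l_1\alpha+l_2\qquad\text{and}\qquad x_0+l_1\alpha+l_2-\tfrac{1+\alpha}3 .$$
A bond changes the depth by less than $1$. Under $\hat\psi(\theta)=\sum\psi(l_1,l_2)e(l_1\theta_1+l_2\theta_2)$, the operator $H_{\rm bulk}$ becomes multiplication by
$$\hat H(\theta)=\begin{pmatrix}0&\bar{\mathbf f}\\ \mathbf f&0\end{pmatrix},\qquad \mathbf f(\theta)=1+e(\theta_1)+e(\theta_2).$$
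The function $|\mathbf f|^2$ vanishes only at the Dirac points $\pm(\frac13,\frac23)$, where it has nondegenerate minima.

Exchanging the sublattices replaces $\alpha$ by $1-\alpha$. Since $1-[0;1,a_2,a_3,\dots]=[0;a_2+1,a_3,\dots]$, the pairs $(q_n,Z_n)$ with $q_n\ge2$ are unchanged.

### 2.2. Rational edges and Toeplitz operators

Let $\alpha=p/N$. The depth of a site now depends only on its sublattice and its row number $l=l_1p+l_2N$. Choose the origin so that $0\le x_0<1/N$. Then $\mathbb H_\sharp$ consists of the $A$-rows $l\ge0$ and the $B$-rows $l\ge m$, where
$$|m-(p+N)/3|<1,\qquad 1\le m\le N.$$
A function $e(-l_1y)\psi(l)$ has quasimomentum $k=-2\pi Ny$. Encode it by $\sum\psi(l)\zeta^l$ on the $A$-rows and by $\sum\psi(l)\zeta^{l-m}$ on the $B$-rows. Then
$$H_\sharp(k)=\begin{pmatrix}0&T^*\\T&0\end{pmatrix},\qquad T=T_h,\quad h=\zeta^{-m}f,\quad f=1+e(y)\zeta^p+\zeta^N .$$
Hence $\delta=\min_{|\zeta|=1}|f|$, and $\mathfrak n(k)$ is the number of eigenvalues of $T^*T$ in $(0,\delta^2)$. The adjoint $T^*=T_{\bar h}$ has the same form, with $(p,m,y)$ replaced by $(N-p,N-m,-y)$.

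We regard functions on the circle as $N$-periodic functions of $t$, through $\zeta=e(t/N)$. In this variable
$$f(t)=1+e(y+\alpha t)+e(t).$$

### 2.3. Roots of the edge polynomial

Put $y_j=y+j\alpha$, and let $J\subset\mathbb R/\mathbb Z$ be the arc $\big(\frac{1-2\alpha}3,\frac{2-\alpha}3\big)$, of length $|J|=\frac{1+\alpha}3$. The segment $(y+\alpha t,t)$, $j\le t\le j+1$, meets a Dirac point exactly when $y_j\in\partial J$. Comparing $|\mathbf f|$ with the distance to the Dirac points gives
$$\min_{[j,j+1]}|f|\asymp\operatorname{dist}(y_j,\partial J).\tag{2.1}$$
The $y_j$ run through a coset of $\frac1N\mathbb Z$. So $N\delta$ is comparable to the distance from $k$ to the band crossings, and $\delta\le C/N$. Also $\delta\le|f(\frac12)|=1$. From now on $\delta>0$.

Factor $f=\mathcal Bg$, where $\mathcal B$ is the Blaschke product of the roots $\zeta_j$ in the disc and $g$ has no roots in the closed disc. Set
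$$u=\zeta^{-m}\mathcal B,\qquad \rho=\frac1{2\pi}(\arg\mathcal B)',\qquad\rho_0=\sum_{j\in\mathbb Z}\mathbf 1_J(y_j)\,\delta_j ,$$
where a prime denotes $d/dt$ and $\delta_j$ is a unit mass at $j$. Then $|u|=1$ and $T=T_uT_g$. The density $\rho$ is the sum of the Poisson kernels of the zeros of $f(t)$ in the upper half-plane.

**Lemma 2.1.** (a) *The half-strip $j<\operatorname{Re}t<j+1$, $\operatorname{Im}t>0$ contains one zero $t_j$ of $f$ if $y_j\in J$, and none otherwise. There are no other zeros with $\operatorname{Im}t>0$.*

(b) *We have $\rho=\rho_0+b_0'-\frac1{2\pi}(\mathcal H\log|f|)'$, where $|b_0|\le C$ and $\int_j^{j+1}\big|\log|f|\big|\,dt\le C$ for all $j$.*

*Proof.* (a) On the vertical sides $e(t)>0$ and $|e(y+\alpha t)|\le1$, so $\operatorname{Re}f>0$. Also $f\to1$ as $\operatorname{Im}t\to\infty$. The number of zeros is therefore a winding number along $[j,j+1]$, which is locally constant in $y_j\notin\partial J$. It suffices to test one point of each arc. Write $t=j+\frac12+s$.

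For $y_j=\frac{1-\alpha}2\in J$ we have $f=1-e(s)-e(\alpha s)$. This equals $-1$ at $s=0$, and its imaginary part has the sign of $-s$, so it winds once. For $y_j=-\frac\alpha2\notin J$ we have $f=1-e(s)+e(\alpha s)$, whose real part is at least $1$.

(b) By (a), $\frac1{2\pi}\arg f$ differs from a primitive of $\rho_0$ by at most $\frac14$ at the integers. Write
$$f=e(t/2)\big[2\cos\pi t+e\big(y+(\alpha-\tfrac12)t\big)\big].$$
The imaginary part of the bracket changes sign at most once on $[j,j+1]$, so $\arg f$ oscillates there by at most $3\pi$. Since $\arg g=\mathcal H\log|f|+\text{const}$, the formula follows. The last bound follows from $3\ge|f|\ge\big|2|\cos\pi t|-1\big|$. ∎

By (a), $\deg\mathcal B$ is within $1$ of $N|J|=(p+N)/3$. So the winding number $\iota=\deg\mathcal B-m$ of $u$ satisfies $|\iota|\le1$, and
$$\dim\ker T=\dim\ker T_u=\max(0,-\iota)\le1.\tag{2.2}$$

## 3. Edge states of rational edges

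For $0<s\le1$, let $\mathcal M(s)$ be the number of eigenvalues of $T_u^*T_u=1-\Gamma_u^*\Gamma_u$ in $[0,s^2)$. Everything rests on the following proposition, proved in Section 5.

**Proposition 3.1.** *Let $q=q_n\ge2$ and $0<s\le1$.*

(a) *If $s\le q^{-C}e^{-\gamma Z_n}$, then $\mathcal M(s)\le CN/q$.*

(b) *For each $K\ge1$ there is $C_K$ such that $\mathcal M(s)\ge KN/q$ whenever $s\ge q^{C_K}e^{-\gamma Z_n}$.*

(c) *If $q=N$, every nonzero singular value of $T$ is at least $(\delta/N)^Ce^{-\gamma Z_n}$.*

(d) *If $p=N-1$, then $\mathcal M(s)\ge(\frac29-\epsilon)N-C_\epsilon\log(2/s)$ for every $\epsilon>0$.*

### 3.1. Comparison of $T$ with $T_u$

If $\|T_u\phi\|<s\|\phi\|$, then $\psi=\phi/g$ satisfies $\|T\psi\|<3s\|\psi\|$. By the min-max principle,
$$T^*T\text{ has at least }\mathcal M(s)\text{ eigenvalues below }9s^2,\quad\text{if }3s\le\delta.\tag{3.1}$$

For the converse, let $P_m$ be the projection onto the space $\mathcal P_m$ of polynomials of degree less than $m$. Note that $\Gamma_u=\Gamma_uP_m$ and $\Gamma_h=\Gamma_hP_m$. For real $\lambda<\delta^2$, let $g_\lambda$ be the outer function with $|g_\lambda|^2=|f|^2-\lambda$, and let $S_\lambda=P_mT_{g/g_\lambda}P_m$. The map $\psi\mapsto\phi=g_\lambda\psi$ is a bijection of $H^2$, and
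$$\Gamma_h\psi=\Gamma_uS_\lambda\phi,\qquad\|T\psi\|^2-\lambda\|\psi\|^2=\|\phi\|^2-\|\Gamma_uS_\lambda\phi\|^2.\tag{3.2}$$

On $\mathcal P_m$ the matrix $S_\lambda$ is triangular, with determinant $(g/g_\lambda)(0)^m$ and inverse $P_mT_{g_\lambda/g}P_m$. If $\lambda<0$ it is a contraction. If $\lambda>0$ its inverse is a contraction. In both cases its singular values $s_j$ lie on one side of $1$, so
$$\sum_j|\log s_j|=|\log|\det S_\lambda||\le D(\lambda):=\frac12\int_0^N\big|\log(1-\lambda/|f|^2)\big|\,dt.\tag{3.3}$$
In Appendix A we check that, for $\lambda<\delta^2$ and $|\lambda|\le c$,
$$D(\lambda)\le C\big(N|\lambda|\log(1/|\lambda|)+|\lambda|^{1/2}\big).\tag{3.4}$$

Let $0<\lambda<\delta^2$ and $0<s<1$. By (3.2), the eigenvalues of $T^*T$ below $\lambda$ are as numerous as the singular values of $\Gamma_uS_\lambda$ above $1$. Now $\Gamma_u$ has $\mathcal M(s)$ singular values above $(1-s^2)^{1/2}$. By (3.3), $S_\lambda$ has at most $2D(\lambda)/s^2$ singular values above $(1-s^2)^{-1/2}$. Hence
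$$\mathfrak n(k)+\dim\ker T\le\mathcal M(s)+\frac2{s^2}\sup_{0<\lambda<\delta^2}D(\lambda).\tag{3.5}$$
Since $\Gamma_u$ has rank at most $m$, we also have $\mathfrak n(k)\le N$.

### 3.2. Proof of Theorem 1.1

(a) By (3.1), (2.2) and Proposition 3.1(b) with $K=2$,
$$\mathfrak n(k)\ge\mathcal M(\delta/3)-1\ge2N/q_n-1\ge N/q_n.$$

(b) We may assume that $N$ is large. Then the supremum in (3.5) is at most $C(\log N)/N$, by (3.4). Let $s$ be the threshold of Proposition 3.1(a). If the constant in the hypothesis is large enough, then $s\ge q_n(\log N)/N$. Both terms in (3.5) are then at most $CN/q_n$.

(c) The lower bound is Proposition 3.1(c). For the upper bound put $s=N^{C_2}e^{-\gamma Z_n}$, with $C_2$ as in Proposition 3.1(b). If $3s\le\delta$, then $\mathcal M(s)\ge2$, and (3.1) and (2.2) give a positive eigenvalue below $3s$. If $3s>\delta$, every eigenvalue in the gap is below $3s$. ∎

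### 3.3. Proof of Theorem 1.5

(a) For a zigzag type edge, $|J|\notin\frac1N\mathbb Z$. So at a band crossing exactly one $y_j$ (with $j$ taken modulo $N$) lies in $\partial J$, and $f$ has exactly one root on the unit circle. This root is simple, because $\alpha e(\pm\frac23)+e(\pm\frac13)\neq0$.

Let $k$ approach the crossing from one side. Replacing $T$ by $T^*$ reflects the roots in the circle and does not change $\mathfrak n(k)$. We may therefore assume that this root lies outside the disc. Then $u$ converges uniformly to a unimodular rational function with the same winding number. So $T_u$ converges in norm to a Fredholm operator whose kernel has the same dimension.

It follows that $\mathcal M(s)=\dim\ker T$ for some fixed $s>0$ and all $k$ near the crossing. The last term of (3.5) tends to $0$ with $\delta$, by (3.4). Thus $\mathfrak n(k)=0$.

(b) Combine (3.1), with $s=\delta/3$, and Proposition 3.1(d).

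(c) Here $Z_n\le CK\log q_n$ and $q_{n+1}\le(K+1)q_n$. So Theorem 1.1(b) applies with some $q_n\ge N^{c_K}$ once $N$ is large. ∎

## 4. Low energy states of irrational edges

### 4.1. Two preliminary facts

**Lemma 4.1.** *For every slope, $\mu_x^\bullet([-E,E])\le C(E^2+x^{-2})$.*

*Proof.* Put $\eta=E+1/x$, which we may assume small. Let $r$ be the largest odd integer below $1/(2\eta)$. Define a polynomial $P$ by
$$P(3\sin\vartheta)=\Big(\frac{\sin r\vartheta}{r\sin\vartheta}\Big)^2.$$
Its degree is less than $x$. So $P(H_\sharp)$ and $P(H_{\rm bulk})$ agree on the unit vector at a site of depth $x$. Moreover $P\ge c$ on $[-\eta,\eta]$, and $0\le P(\lambda)\le C\eta^2/(\eta^2+\lambda^2)$ on $[-3,3]$. Hence
$$\mu_x^\bullet([-E,E])\le C\int P(|\mathbf f|)^2\,d\theta\le C\eta^2.\qquad∎$$

Next, each moment of $\mu_x^\bullet$ depends only on which of finitely many sites belong to $\mathbb H_\sharp$. For all but countably many $x$ it is therefore continuous in the slope at $\alpha$. Thus $\nu_R$ depends weakly continuously on the slope.

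We approximate $\alpha$ by fractions $p/N$. Eventually these share the first $n$ partial quotients of $\alpha$, and $N\to\infty$. For such a slope and an integer $R$, the restriction of $\chi_R$ to the $A$-rows projects onto the polynomials of degree less than $RN$, and
$$\int_0^R\mu^A_x([-E,E])\,dx=\frac1N\Big\langle\operatorname{tr}\chi_R\Pi_E\Big\rangle,\qquad\Pi_E=\mathbf 1_{[0,E^2]}(T^*T).\tag{4.1}$$
The brackets denote the average over $x_0\in[0,1/N)$ and $y\in[0,1)$. Lower bounds for (4.1) pass to the limit because $[-E,E]$ is closed. Upper bounds pass to the limit after doubling $E$, which only changes $C$.

### 4.2. Proof of Theorem 1.2(b)

Write $q=q_n$, and let $s$ be the threshold of Proposition 3.1(a). By hypothesis we may assume that $\eta=E/s\le cq^{-2}$.

The range of $\Pi_E$ contains a closed subspace of codimension at most $CN/q$ on which
$$s\|f\psi\|\le\|T_ug\psi\|=\|T\psi\|\le E\|\psi\|.$$
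Let $\Pi'$ be the projection onto it. Then $\|(|f|^2+\eta^2)^{1/2}\Pi'\|^2\le2\eta^2$. Therefore, by (3.4),
$$\operatorname{tr}\chi_q\Pi'\le2\eta^2\big\|\chi_q(|f|^2+\eta^2)^{-1/2}\big\|_{HS}^2=2q\int_0^N\frac{\eta^2\,dt}{|f|^2+\eta^2}\le4qD(-\eta^2)\le CqN\eta .$$
So $\operatorname{tr}\chi_q\Pi_E\le CN/q$. By (4.1), and its counterpart with the sublattices exchanged, $\nu_q([-E,E])\le C/q$. By Lemma 4.1, the depths between $q$ and $1/E$ contribute at most $C/q$. ∎

### 4.3. Proof of Theorem 1.2(a)

Let $K\ge2$ be an absolute constant, fixed below, and put $s=q^{C_K}e^{-\gamma Z_n}$. By taking $C$ large in the hypothesis, we may assume that $s\le q^{-C'}E$ for any given absolute $C'$. Note that $\log(1/s)\le q$.

*Step 1: a space of approximate zero modes.* Take $\lambda=-s^2$ and $N\ge1/s$. By (3.4), $D(\lambda)\le CNs^2q$. By (3.3), all but $N/q$ singular values of $S_\lambda$ are at least $1-Cs^2q^2$.

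The spectral subspace counted by $\mathcal M(s)$ lies in $\mathcal P_m$ and has dimension at least $KN/q$. Hence there is a subspace of $\mathcal P_m$, of dimension at least $(K-1)N/q$, on which
$$\|\Gamma_uS_\lambda\phi\|^2\ge(1-Cs^2q^2)\|\phi\|^2 .$$
Let $\mathcal W$ be its image under $\phi\mapsto\psi=\phi/g_\lambda$. By (3.2),
$$\|T\psi\|^2+s^2\|\psi\|^2\le Cs^2q^2\|\phi\|^2,\qquad\|\phi\|\le2\|\Gamma_h\psi\|\le6\|\chi_1\psi\|.$$
So, with a constant $C_*$ independent of $K$,
$$\|T\psi\|\le C_*qs\|\chi_1\psi\|,\qquad\|\psi\|\le C_*q\|\chi_1\psi\|\qquad(\psi\in\mathcal W).\tag{4.2}$$
Put $E_*=8C_*qs$, which is at most $E$.

*Step 2: the bound on $\nu_1$.* For $\psi\in\mathcal W$,
$$\|\chi_1\Pi_{E_*}\psi\|\ge\|\chi_1\psi\|-\|T\psi\|/E_*\ge c\|\psi\|/q.$$
Hence $\operatorname{tr}\chi_1\Pi_{E_*}\ge cN/q^3$. By (4.1), $\nu_1([-E,E])\ge c/q^3$.

*Step 3: the bound on $\mathcal N$.* Let $\eta$ be a function of the depth that equals $1$ on $[0,1]$, vanishes beyond $R=\lceil2/s\rceil$, takes values in $[0,1]$ and has Lipschitz constant at most $s$. By (4.2), multiplication by $\eta$ is injective on $\mathcal W$, and
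$$\|T\eta\psi\|\le\|T\psi\|+3s\|\psi\|\le\tfrac12E_*\|\eta\psi\|.$$
Thus $\|\Pi_{E_*}\eta\psi\|^2\ge\frac34\|\eta\psi\|^2$. Summing over an orthonormal basis of $\eta\mathcal W$ and using (4.1), we get
$$\nu_R([-E_*,E_*])\ge\tfrac34(K-1)/q .$$
By Lemma 4.1, the depths between $q$ and $R$ contribute at most $C(1/q+RE_*^2)\le C''/q$, where $C''$ does not depend on $K$. Choose $K$ with $\frac34(K-1)\ge C''+1$. Then $\mathcal N(E)\ge\nu_q([-E_*,E_*])\ge1/q$. ∎

## 5. The potential of a honeycomb edge polynomial

We now prove Proposition 3.1. Put
$$F(\zeta)=\prod_j(1-\bar\zeta_j\zeta),\qquad w=\log|F| .$$
Up to a unimodular constant, $u=\zeta^\iota\bar F/F$. Our strategy is as follows.

1. The function $w$ is the logarithmic potential of $\rho$, and $\rho$ is coded by the rotation by $\alpha$.
2. The scales between $1$ and $q_n$ make $w$ oscillate by about $\gamma Z_n$ on every interval of length $8q_n$.
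3. The remaining scales can be removed at the cost of $CN/q_n$ dimensions. This gives the upper bound.
4. If $\mathcal M(s)$ is small, then $w$ is the sum of the potential of a few charges and a function of oscillation about $\log(1/s)$. This gives the lower bound.

### 5.1. Decomposition into scales

Let $U$ act on periodic distributions by the multiplier $-1/(2|\xi|)$ for $\xi\ne0$, and $0$ for $\xi=0$. In period $1$ this is convolution with $\log|2\sin\pi t|$. We have $U\partial_t=\pi\mathcal H$, and so $w=U\rho$.

Fix an even Schwartz function $\Phi\ge0$ with $\int\Phi=1$ and $\hat\Phi$ supported in $[-\frac14,\frac14]$. Put $\Phi_R=R^{-1}\Phi(\cdot/R)$, and define $\Psi$ by $\hat\Psi(\xi)=\frac12\operatorname{sgn}(\xi)\hat\Phi'(\xi)$. Then $\int\Psi=0$. Integration by parts in $\xi$ shows that, for $\Theta=\Phi$ or $\Psi$,
$$|\Theta|+|\mathcal H\Theta'|\le C(1+|t|)^{-2},\qquad|\Theta'|\le C(1+|t|)^{-3}.\tag{5.1}$$
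Comparing multipliers, for any periodic measure $\mu$,
$$(\Phi_{R_1}-\Phi_{R_2})*U\mu=L_{R_1,R_2}*\mu,\qquad L_{R_1,R_2}=\int_{R_1}^{R_2}\Psi(\cdot/R)\,\frac{dR}R .$$
For $R\ge2$,
$$|L_{1,R}(t)|\le C(1+|t|/R)^{-2}\log R,\qquad\|L_{1,R}'\|_{L^1}\le C\log R.\tag{5.2}$$

The scales below $1$ are handled by the following observation. Let $w_*$ be the part of $w$ coming from the zeros with $\operatorname{Im}t_j\ge\sigma$, where $\sigma\le\frac12$. Then
$$|w_*-\Phi_1*w_*|\le C\log(1/\sigma).\tag{5.3}$$
Indeed, by the product formula for the sine, $w_*$ is the sum of the functions $\log|t-t_j|$, up to additive constants. Each of these differs from its $\Phi$-average by $O(\log(1/\sigma))$. For $|t-j|\ge2$ the difference is $O(|t-j|^{-2})$, because $\Phi$ is even and the second derivative is at most $|t-t_j|^{-2}$. By Lemma 2.1 there is at most one zero for each $j$.

### 5.2. The roots seen at a given scale

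**Lemma 5.1.** *Let $\Theta=\Phi$ or $\Psi$, and let $R\ge q_i$. There is an arc $I_i\subset\mathbb R/\mathbb Z$, whose length is the fractional part of $(p_i+q_i+\varepsilon_i)/3$, such that with $G_i(t)=\mathbf 1_{I_i}(q_iy+\varepsilon_it)-|I_i|$,*
$$\Theta(\cdot/R)*\rho=\Theta(\cdot/R)*\Big(|J|+\frac{G_i}{q_i}\Big)+O(1+R|\varepsilon_i|).$$
*The arc does not depend on $R$ or $\Theta$. In particular,*
$$\big|\Theta(\cdot/R)*(\rho-|J|)\big|\le CR/q_i\qquad(R\ge q_i).\tag{5.4}$$

*Proof.* By Lemma 2.1(b) and (5.1), we may replace $\rho$ by $\rho_0$ with error $O(1)$. Fix $t$, and put $\Theta_*(s)=\Theta((t-s)/R)$. We must evaluate $\sum_j\Theta_*(j)\mathbf 1_J(y_j)$.

For a residue $r$ modulo $q_i$, consider the step function
$$\beta_r(s)=\mathbf 1_J\big(y+(rp_i+\varepsilon_is)/q_i\big).$$
It equals $\mathbf 1_J(y_j)$ at every integer $s=j\equiv r$. Put
$$\Delta_r(s)=\sum_{j\equiv r,\ j>s}\Theta_*(j)-\frac1{q_i}\int_s^\infty\Theta_* .$$
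The spectrum of $\Theta_*$ lies in $|\xi|<1/q_i$. So $\Delta_r(-\infty)=0$, by Poisson summation. We may therefore compare the sum with the integral on whichever side of $s$ does not contain $t$. With (5.1) this gives
$$|\Delta_r(s)|\le C(1+|s-t|/R)^{-2}.$$

The difference between $\sum_{j\equiv r}\Theta_*(j)\beta_r(j)$ and $q_i^{-1}\int\Theta_*\beta_r$ is a sum of terms $\pm\Delta_r(s)$, one for each jump $s$ of $\beta_r$. The jumps of all the $\beta_r$ together form two arithmetic progressions of step $1/|\varepsilon_i|$ (there are none if $\varepsilon_i=0$). The total error is thus $O(1+R|\varepsilon_i|)$.

Finally, $\sum_r\beta_r(s)$ counts the points of $q_iy+\varepsilon_is+\mathbb Z$ in a fixed interval of length $q_i|J|=(p_i+q_i+\varepsilon_i)/3$. So it equals $q_i|J|+G_i(s)$. ∎

### 5.3. The oscillation of the potential

**Proposition 5.2.** *Let $q=q_n\ge2$ and $w_n=(\Phi_1-\Phi_q)*w$. On every interval of length at least $8q$,*
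$$\operatorname{osc}w_n=\gamma Z_n+O(\log q).$$

*Proof.* We have $w_n=\sum_{i<n}L_{q_i,q_{i+1}}*\rho$. In the $i$-th term $R|\varepsilon_i|\le1$, by (1.1). Since $\int\Psi=0$, Lemma 5.1 shows that this term equals
$$q_i^{-1}L_{q_i,q_{i+1}}*G_i+O(\log(q_{i+1}/q_i)).$$

Extend the integral defining $L$ to all $R>0$. The range $R<q_i$ contributes $O(1)$. The range $R>q_{i+1}$ contributes nothing, because the frequencies of $G_i$ have modulus at least $|\varepsilon_i|\ge1/(2q_{i+1})$. The full integral is
$$\frac{UG_i(t)}{q_i}=\frac1{q_i|\varepsilon_i|}\int_{I_i}\log|2\sin\pi(q_iy+\varepsilon_it-\vartheta)|\,d\vartheta .$$

Move one end of $I_i$ by $|\varepsilon_i|/3$, so that its length becomes a multiple of $\frac13$. This changes the last expression by $O(q_i^{-1}\log(2q))$, which is summable in $i$. If $p_i+q_i\equiv0$, the new arc is empty or the whole circle, and its potential vanishes. Otherwise the new arc or its complement has length $\frac13$. Using (1.1) and $n\le C\log q$, we obtain, for suitable signs and phases $\vartheta_i$,
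$$w_n(t)=\sum_{\substack{i<n\\p_i+q_i\not\equiv0}}\pm a_{i+1}V(\varepsilon_it+\vartheta_i)+O(\log q),\qquad V(\vartheta)=\int_{-1/6}^{1/6}\log|2\sin\pi(\vartheta-\vartheta')|\,d\vartheta'.\tag{5.5}$$

The function $V$ is even, and increasing on $[0,\frac12]$. Its extreme values are
$$V(0)=-\tfrac1\pi\mathrm{Cl}_2(\tfrac\pi3),\qquad V(\tfrac12)=\tfrac1\pi\mathrm{Cl}_2(\tfrac{2\pi}3)=\tfrac2{3\pi}\mathrm{Cl}_2(\tfrac\pi3).$$
So $\operatorname{osc}V=\gamma$, and the upper bound follows.

For the lower bound, start at the midpoint of the interval. For $i=n-1,\dots,0$ in turn, move $t$ by at most $1/(2|\varepsilon_i|)\le q_{i+1}$ so as to maximize the $i$-th term of (5.5), if there is one. The total displacement is at most $4q$.

The moves made after step $i$ add up to at most $4q_i$. Since $V$ is bounded, and smooth near its extrema, they lower the $i$-th term by at most $Ca_{i+1}q_i|\varepsilon_i|\le C$. So all terms are simultaneously within $O(1)$ of their maxima. The same construction works for the minima. ∎

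### 5.4. Proof of Proposition 3.1(a) and (c)

(a) Call a zero $t_j$ *close* if $\operatorname{Im}t_j<1/q$, and *far* otherwise. Split $\mathcal B=\mathcal B_c\mathcal B_f$, and split $F,w,\rho$ accordingly.

In the upper half-plane $|f'|\le4\pi$. So by (2.1), a close zero has $y_j$ within $C/q$ of $\partial J$. Any $q$ consecutive $y_j$ are $1/(2q)$-separated. Hence $\rho_c$ has mass at most $C$ on each interval of length $q$. With (5.2), this gives
$$\Phi_q*\rho_c=O(1/q),\qquad L_{1,q}*\rho_c=O(\log q).$$

Define $X=\exp(\log F_f-\Phi_q*\log F_f)$, so that $X^{\pm1}\in H^\infty$. Then
$$\log|X|=(w_f-\Phi_1*w_f)+w_n-L_{1,q}*\rho_c .$$
By (5.3) and Proposition 5.2,
$$\operatorname{osc}\log|X|\le\gamma Z_n+C\log q.\tag{5.6}$$

The function $v=\zeta^{-m}\mathcal B_fX/\bar X$ is unimodular, and
$$\frac1{2\pi}(\arg v)'=\Phi_q*\rho_f-\frac mN=O(1/q).$$
Here we used (5.4) with $R=q$, and $m/N=|J|+O(1/N)$. In terms of the Fourier coefficients $v_r$ of $v$ in the variable $\zeta$,
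$$\|\Gamma_v\|_{HS}^2=\sum_{r<0}|r||v_r|^2\le\Big(\sum_rr^2|v_r|^2\Big)^{1/2}\le CN/q .$$
So $\|T_v\phi\|\ge\frac12\|\phi\|$ on a subspace of codimension at most $CN/q$.

Finally, $T_u=T_{\bar X}T_vT_{\mathcal B_c/X}$. The first factor has inverse $T_{1/\bar X}$, and the last is a multiplication operator. Hence
$$\|T_u\psi\|\ge\frac{\min|X|}{2\max|X|}\|\psi\|$$
on a subspace of codimension at most $CN/q$. Together with (5.6), this proves (a).

(c) All zeros have $\operatorname{Im}t_j\ge\delta/(4\pi)$, and $\Phi_N*w=0$. So (5.3) and Proposition 5.2 give $\operatorname{osc}w\le\gamma Z_n+C\log(N/\delta)$.

Up to a unimodular constant, $T=T_{\bar F}T_{\zeta^\iota g/F}$ if $\iota\ge0$, and $T=T_{\bar\zeta}T_{\bar F}T_{g/F}$ if $\iota=-1$. In both cases $\|T\psi\|\ge\delta e^{-\operatorname{osc}w}\|\psi\|$ on a subspace of codimension $\dim\ker T$. ∎

### 5.5. Proof of Proposition 3.1(b) and (d)

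We use the Adamyan–Arov–Krein theorem ([AAK]; [Pe, Chapter 4]) in the following form.

> If $\Gamma_u$ has at most $\mathcal M$ singular values greater than $\beta$, then $\inf\|u\mathcal B_2-\phi\|_\infty\le\beta$. The infimum is over $\phi\in H^\infty$ and Blaschke products $\mathcal B_2$ of degree at most $\mathcal M$.

Apply this with $\mathcal M=\mathcal M(s)$ and $\beta=(1-s^2)^{1/2}$. Since $u\mathcal B_2$ is continuous, we may replace $\phi(\zeta)$ by $\phi(r\zeta)$ with $r<1$ close to $1$. We obtain $\phi$, holomorphic near the closed disc, with $|u\mathcal B_2-\phi|\le1-s^2/4$ on the circle.

On the circle, $s^2/4\le|\phi|\le2$, and $\phi/(u\mathcal B_2)$ has positive real part. Therefore $\phi=\mathcal B_1e^{2Y}$, where $Y$ is holomorphic and $\mathcal B_1$ is a Blaschke product, with
$$\deg\mathcal B_1=\deg\mathcal B_2+\iota\le\mathcal M+1,\qquad\operatorname{osc}\operatorname{Re}Y\le\log(1/s)+2 .$$
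Put $\rho_i=\frac1{2\pi}(\arg\mathcal B_i)'$ for $i=1,2$. This is nonnegative and has mass $\deg\mathcal B_i$ per period. Comparing arguments gives
$$\rho-\frac mN=\rho_1-\rho_2+\frac1\pi(\operatorname{Im}Y)'+b',\qquad|b|\le\tfrac14.\tag{5.7}$$

(b) We may assume $\log(1/s)\le\gamma Z_n\le q$. Convolve (5.7) with $L=L_{1,q^2}$:
$$w_n+L_{q,q^2}*\rho=L*(\rho_1-\rho_2)-\Phi_1*\operatorname{Re}Y+\Phi_{q^2}*\operatorname{Re}Y+L'*b .$$
We compare the oscillations of the terms on an interval $\mathcal I$ of length $8q$.

- By Proposition 5.2, $w_n$ oscillates by at least $\gamma Z_n-C\log q$.
- For $R\ge q$, the function $\Psi(\cdot/R)*\rho$ is $O(R/q)$ by (5.4), and its frequencies are at most $1/R$. By Bernstein's inequality its derivative is $O(1/q)$. So $L_{q,q^2}*\rho$ oscillates by $O(\log q)$.
- Since $\Phi\ge0$, the term $\Phi_1*\operatorname{Re}Y$ oscillates by at most $\log(1/s)+2$.
- The derivative of $\Phi_{q^2}*\operatorname{Re}Y$ is $O(1/q)$, so this term oscillates by $O(1)$.
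- By (5.2), $L'*b=O(\log q)$.
- The term $L*(\rho_1-\rho_2)$ oscillates by at most $\int_{\mathcal I}|L'|*(\rho_1+\rho_2)$. The average of this integral over all positions of $\mathcal I$ is $\frac{8q}N\|L'\|_{L^1}(\deg\mathcal B_1+\deg\mathcal B_2)$.

Choose a position at which the last integral does not exceed its average. Since $q\le N$, we conclude that
$$\gamma Z_n-\log(1/s)\le C\Big(1+\frac{q\,\mathcal M(s)}N\Big)\log q .$$
This implies (b).

(d) Here $y_j\equiv y-j/N$, so $\rho_0$ vanishes on an interval of length $N/3+O(1)$. Let $N$ be large. Let $\eta$ be a translate of a fixed smooth function on $\mathbb R/\mathbb Z$, with $0\le\eta\le1$ and $\int\eta\ge\frac13-\epsilon$, such that $\eta(t/N)$ is supported in that interval modulo $N$.

Integrate (5.7) against $\eta(t/N)$ over a period. In the terms involving $Y$, $b$ and $\rho-\rho_0$, use Lemma 2.1(b) and $\operatorname{Im}Y=\mathcal H\operatorname{Re}Y+\text{const}$, and move the derivatives and $\mathcal H$ onto $\eta$. These terms are $O_\epsilon(\log(2/s))$. Hence
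$$\mathcal M(s)\ge\int_0^N\eta(t/N)\rho_2\,dt\ge m(\tfrac13-\epsilon)-C_\epsilon\log(2/s).$$
Since $m=\frac23N+O(1)$, (d) follows. ∎

## 6. Typical edges

We use Lévy's theorem, that $n^{-1}\log q_n\to\pi^2/(12\log2)$ for almost every $\alpha$ [IK]. We also use the following lemma, proved in Appendix B.

**Lemma 6.1.** *The ratio $Z_n/(n\log n)$ tends to $3/(4\log2)$ in measure. For almost every $\alpha$ its lower limit is at least $3/(4\log 2)$.*

*Proof of Theorem 1.3.* For a large parameter $\Lambda$ and a small $\epsilon>0$, let
$$n_\pm=\Big\lfloor(1\pm\epsilon)\frac{4\log2}{3\gamma}\,\frac\Lambda{\log\Lambda}\Big\rfloor .$$
For almost every $\alpha$, as $\Lambda\to\infty$,
$$\log q_{n_\pm}\sim(1\pm\epsilon)\kappa\,\frac\Lambda{\log\Lambda}=o(\Lambda),\qquad\gamma Z_{n_+}\ge(1+\epsilon/2)\Lambda\ \text{ eventually}.\tag{6.1}$$
Outside a set of measure $o(1)$ we also have $\gamma Z_{n_-}\le(1-\epsilon/2)\Lambda$.

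(b) Take $\Lambda=\log(1/E)$. Apply Theorem 1.2(a) with $n_+$ and Theorem 1.2(b) with $n_-$. This gives convergence in measure, and shows that the upper limit is at most $\kappa$ almost everywhere. Equality follows by passing to a subsequence that converges almost everywhere.

(a) Take $\Lambda=\log N$, so that $\log(1/\delta)\sim\Lambda$. Consider the set of $\alpha$ that satisfy the three estimates above, the first to within a factor $1\pm\epsilon$. It has measure $1-o(1)$. It is a union of intervals on which $a_1,\dots,a_{n_+}$ are constant, and each of these has length at least $1/(2q_{n_+}^2)=N^{-o(1)}$.

By Möbius inversion, an interval $I$ contains $|I|\varphi(N)+O(N^{o(1)})$ reduced fractions with denominator $N$, where $\varphi$ is Euler's function. So all but $o(\varphi(N))$ of these fractions lie in the set. Now apply Theorem 1.1(a) with $n_+$ and Theorem 1.1(b) with $n_-$, and rename $\epsilon$.

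(c) For a probability measure $\mu$ with $\hat\mu(t)=\int e^{-it\lambda}d\mu(\lambda)$, the Fejér kernel gives
$$\tfrac12\mu\big([-\tfrac1\tau,\tfrac1\tau]\big)\le\frac1\tau\int_{-\tau}^\tau\Big(1-\frac{|t|}\tau\Big)\hat\mu(t)\,dt\le2\Big(\frac1\tau\int_0^\tau|\hat\mu|^2dt\Big)^{1/2}.$$
Hence $\mathcal R(\tau)\ge c\,\nu_1([-1/\tau,1/\tau])^2$. With $\Lambda=\log\tau$, Theorem 1.2(a) and (6.1) give $\mathcal R(\tau)\ge cq_{n_+}^{-6}$ for large $\tau$. Finally, $6\kappa<13$. ∎

## 7. Radiation from an irrational edge

In this section constants may depend on $\alpha$ and on a fixed $E_0>0$. We use two classical results.

- *Kato smoothness* [RS, Theorems XIII.23 and XIII.30]. Let $\chi$ be bounded and let $\Omega\subset\mathbb R$ be closed. Suppose that $|\epsilon|\,\|\chi(H_\sharp-E-i\epsilon)^{-1}\|^2$ is bounded for $E\in\Omega$ and $0<|\epsilon|<1$. Then, with $\Pi=\mathbf 1_\Omega(H_\sharp)$, the range of $\Pi\chi^*$ lies in the absolutely continuous subspace, and $\int\|\chi e^{-itH_\sharp}\Pi\psi\|^2dt<\infty$ for all $\psi$.
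- *The Logvinenko–Sereda theorem* [Ko]. Suppose that $\mathcal E\subset\mathbb R$ meets every interval of length $\ell$ in measure at least $\beta>0$. Then $\|\phi\|_{L^2(\mathbb R)}\le C\|\phi\|_{L^2(\mathcal E)}$ for all $\phi\in L^2$ with spectrum in a given bounded interval. The constant depends only on $\ell$, $\beta$ and that interval.

*Proof of Theorem 1.4.* Choose a smooth real function $\eta\not\equiv0$ on the torus, supported where $|\mathbf f|\le E_0/2$. We let functions of $\theta$ act on $l^2(\mathbb H)$ as Fourier multipliers. Write $\eta^2=\sum c_le(l\cdot\theta)$, summed over $l\in\mathbb Z^2$, and put
$$W=c_0+2\sum_{l_1\alpha+l_2>0}c_le(l\cdot\theta).$$
The series converges absolutely. Since $\alpha$ is irrational, $\operatorname{Re}W=\eta^2$. Each term of the sum is a translation away from the edge, so $W$ maps $l^2(\mathbb H_\sharp)$ into itself.

Let $E_0\le|E|\le3$ and $\psi\in l^2(\mathbb H_\sharp)$. On the support of $\eta$ the matrix $E-\hat H$ is definite, so
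$$\big|\operatorname{Re}\langle W\psi,(E-H_\sharp)\psi\rangle\big|=\Big|\int\eta^2\langle\hat\psi,(E-\hat H)\hat\psi\rangle\,d\theta\Big|\ge\frac{E_0}2\|\eta\psi\|^2 .$$
Take $\psi=(H_\sharp-z)^{-1}\psi_0$ with $z=E+i\epsilon$. Then $\|(E-H_\sharp)\psi\|\le\|\psi_0\|$ and $\|\psi\|\le\|\psi_0\|/|\epsilon|$. Hence
$$|\epsilon|\,\|\eta\psi\|^2\le C\|\psi_0\|^2.\tag{7.1}$$

On the whole honeycomb,
$$(H_{\rm bulk}-z)\psi=\psi_0+b,\tag{7.2}$$
where $b$ is supported at depths in $[-1,0)$. We claim that $\|b\|\le C\|\eta b\|$ for every such $b$. By density we may assume that $b$ has finite support. For each $\theta$, the function
$$r\mapsto\Phi(r)\,\hat b(\theta+r(\alpha,1))$$
has spectrum in a fixed interval. The linear flow in the direction $(\alpha,1)$ is minimal. So the set of $r$ for which $|\eta(\theta+r(\alpha,1))|\ge\frac12\max|\eta|$ satisfies the Logvinenko–Sereda hypothesis, uniformly in $\theta$. Applying that theorem and integrating over $\theta$ proves the claim. With (7.1) and (7.2) we obtain $|\epsilon|\|b\|^2\le C\|\psi_0\|^2$.

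Every site is the deepest neighbor of exactly one site $\omega$. Equation (7.2) at $\omega$ expresses the value of $\psi$ at that deepest neighbor through $\psi_0+b$ and values of $\psi$ at sites that are shallower by at least $\min(\alpha,1-\alpha,\frac13)$. Since $\psi$ vanishes at negative depths, finitely many steps give
$$\|\chi_R\psi\|\le C_R(\|\psi_0\|+\|b\|).$$
Thus $|\epsilon|\|\chi_R(H_\sharp-z)^{-1}\|^2\le C_R$, and Kato's theorem applies with $\Omega=\{E_0\le|E|\le3\}$.

The ranges of the $\chi_R$ span a dense subspace, so the spectrum in $\Omega$ is absolutely continuous. The function $\|\chi_Re^{-itH_\sharp}\Pi\psi\|^2$ is integrable and Lipschitz in $t$, so it tends to $0$. Letting $E_0\to0$ proves the first assertion.

Finally, Theorem 1.2(b) gives $\nu_R(\{0\})\le C/q_n$ for every $n$. So $\mu_x^\bullet(\{0\})=0$ for almost every $x$. There are countably many sites, so the kernel is trivial for almost every position of $\mathbf l$. Dominated convergence gives $\mathcal R(\tau)\to0$. ∎

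## Appendix A. Proof of (3.4)

Put $\varrho^2=|f|^2-\max(\lambda,0)>0$, so that $2D(\lambda)=\int_0^N\log(1+|\lambda|/\varrho^2)\,dt$. We claim that
$$M(r):=\big|\{t\in[0,N]:\varrho(t)\le r\}\big|\le Cr(Nr+1).$$

This is trivial unless $r$ is small. In that case $|f|$ is small on the set, and at most $r+\delta\le r+C/N$. By (2.1), the set meets at most $C(Nr+1)$ of the intervals $[j,j+1]$. In each of them it lies in at most two subintervals, on which $(y+\alpha t,t)$ is near a Dirac point. There $\varrho^2$ is positive and has second derivative at least $c$. So $\varrho\le r$ only on a set of length at most $Cr$. This proves the claim.

Now insert the claim for $r\le1$, and $M(r)\le N$ for $r\ge1$, in
$$D(\lambda)=\int_0^\infty M(r)\,\frac{|\lambda|\,dr}{r(r^2+|\lambda|)} .$$
This gives (3.4). ∎

## Appendix B. Proof of Lemma 6.1

Let $z_i=1$ if $p_i+q_i\not\equiv0\pmod3$, and $z_i=0$ otherwise. Let $\sigma_i=q_{i-1}/q_i=[0;a_i,\dots,a_1]$. We first show that, almost everywhere,
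$$\frac1n\sum_{i<n}z_i(1+\sigma_i)\to\frac3{4\log2}.\tag{B.1}$$

Jager and Liardet ([JL]; see also [Bo]) proved that the map
$$(\alpha,Q)\mapsto\Big(\{1/\alpha\},\ Q\begin{pmatrix}0&1\\1&a_1\end{pmatrix}\Big)$$
on $[0,1]\times GL_2(\mathbb Z/3\mathbb Z)$ is ergodic for the product of the Gauss measure and the uniform measure. Starting from the identity, the matrix $Q_i$ after $i$ steps has second column $(p_i,q_i)$ modulo $3$.

Replace $\sigma_i$ by $[0;a_i,\dots,a_{i-r+1}]$, with an error that tends to $0$ uniformly as $r\to\infty$. The summand in (B.1) is then a function of $Q_{i-r}$ and these $r$ digits. If $Q_{i-r}$ is uniformly distributed, $z_i$ has mean $\frac34$ whatever the digits are. Under the Gauss measure, the law of a block of digits is invariant under reversal [IK]. So the ergodic theorem gives the limit
$$\frac34\int_0^1(1+\sigma)\,\frac{d\sigma}{(1+\sigma)\log2}=\frac3{4\log2},$$
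which is (B.1).

The rest is Khinchin's truncation argument. Under Lebesgue measure,
$$\mathbb P(a_{i+1}\ge j\mid a_1,\dots,a_i)=\frac{1+\sigma_i}{j+\sigma_i}.$$
Put $K=\lfloor n\sqrt{\log n}\rfloor$ and $X_i=z_i\min(a_{i+1},K)$. Given $a_1,\dots,a_i$, the variable $X_i$ has mean $z_i(1+\sigma_i)\log K+O(1)$ and second moment at most $4K$. By (B.1), the sum of these means over $i<n$ is asymptotic to $3n\log n/(4\log2)$.

The centered variables are orthogonal. So their sum exceeds $\epsilon n\log n$ in modulus with probability at most $4\epsilon^{-2}(\log n)^{-3/2}$. This bound is summable along $n=\lfloor(1+\epsilon)^j\rfloor$. Since $Z_n\ge\sum_{i<n}X_i$ and $Z_n$ is nondecreasing, the Borel–Cantelli lemma gives the statement about the lower limit. Finally, $Z_n=\sum_{i<n}X_i$ outside a set of measure at most $2n/K\to0$. This gives convergence in measure. ∎

## References

[AAK] V. M. Adamyan, D. Z. Arov, M. G. Krein, Analytic properties of Schmidt pairs for a Hankel operator and the generalized Schur–Takagi problem, *Math. USSR-Sb.* 15 (1971).

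[AiB] C. Aistleitner, B. Borda, Quantum invariants of hyperbolic knots and extreme values of trigonometric products, arXiv:2006.08578.

[AkB] A. R. Akhmerov, C. W. J. Beenakker, Boundary conditions for Dirac fermions on a terminated honeycomb lattice, *Phys. Rev. B* 77 (2008).

[AW] P. Amenoagbadji, M. I. Weinstein, Continuum honeycomb Schrödinger operators with incommensurate line defects, arXiv:2604.16712.

[BD] S. Bettin, S. Drappeau, Modularity and value distribution of quantum invariants of hyperbolic knots, *Math. Ann.* 382 (2022).

[Bo] B. Borda, Equidistribution of continued fraction convergents in $\mathrm{SL}(2,\mathbb Z_m)$ with an application to local discrepancy, arXiv:2303.08504.

[DUM] P. Delplace, D. Ullmo, G. Montambaux, The Zak phase and the existence of edge states in graphene, arXiv:1109.4608.

[FFW] C. L. Fefferman, S. Fliss, M. I. Weinstein, Discrete honeycombs, rational edges and edge states, *Comm. Pure Appl. Math.* 77 (2024); arXiv:2203.03775.

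[Go] D. Gontier, Spectral properties of periodic systems cut at an angle, *C. R. Math.* 359 (2021).

[IK] M. Iosifescu, C. Kraaikamp, *Metrical Theory of Continued Fractions*, Kluwer, 2002.

[JL] H. Jager, P. Liardet, Distributions arithmétiques des dénominateurs de convergents de fractions continues, *Indag. Math.* 50 (1988).

[Ko] O. Kovrijkine, Some results related to the Logvinenko–Sereda theorem, *Proc. Amer. Math. Soc.* 129 (2001).

[MP] N. Makarov, A. Poltoratski, Beurling–Malliavin theory for Toeplitz kernels, *Invent. Math.* 180 (2010).

[Pa] O. G. Parfenov, Estimates of the singular numbers of the Carleson imbedding operator, *Math. USSR-Sb.* 59 (1988).

[Pe] V. V. Peller, *Hankel Operators and Their Applications*, Springer, 2003.

[Ro] M. Rosenblum, The absolute continuity of Toeplitz's matrices, *Pacific J. Math.* 10 (1960).

[RS] M. Reed, B. Simon, *Methods of Modern Mathematical Physics IV*, Academic Press, 1978.

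[SS] H. Schulz-Baldes, T. Stoiber, Harmonic analysis in operator algebras and its applications to index theory and topological solid state systems, arXiv:2206.07781.

[WAG] M. Wimmer, A. R. Akhmerov, F. Guinea, Robustness of edge states in graphene quantum dots, arXiv:1003.4602.
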